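# Minimal Möbius bands bounded by a great circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Lawson's ruled Möbius band is, up to congruence, the only embedded minimal Möbius band in the round 3-sphere whose boundary is a great circle. No assumption on symmetry, area or Morse index is made. Darboux transformations of the boundary, viewed as a polarized curve, preserve embeddedness and lead to a band that contains a second great circle arc. The holonomies along these two curves then determine the original band.

**MSC 2020.** *53A10*, *53C42*, 53A31, 37K25, 37K35

**Keywords.** minimal surface; Möbius band; Lawson conjecture; polarized curve; Darboux transformation; loop of connections; two-piece property.

## 1. Introduction

The transformations of an integrable surface can be used to prove uniqueness as well as to produce examples. If they respect the global hypotheses of a problem, then an unknown solution may be replaced by a more symmetric one with the same invariants.

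We apply this principle to compact minimal surfaces in $S^3$ that are bounded by a great circle $C$. An orientable embedded surface of this kind is a hemisphere, see [8]. Without orientability this fails, because of the *Lawson band*

$$
\{(\cos\tau\,e^{is},\ \sin\tau\,e^{2is})\mid 0\le\tau\le\pi,\ s\in\mathbb R\}\subset S^3\subset\mathbb C^2, \tag{1.1}
$$

which is one half of a Klein bottle from [12]. The cone over it is a model for a boundary singularity of a minimal hypersurface in $\mathbb R^4$.

Our aim is to settle the boundary analogue of the Lawson conjecture, see Thm 3.7: *every embedded minimal Möbius band in $S^3$ bounded by a great circle is congruent to (1.1).* To our knowledge the question is due to Bernstein and Ketover [1], who characterized (1.1) under an additional hypothesis on the Morse index. This attribution is from memory, and none of their results is used.

Embeddedness cannot be dropped, as one sees by replacing $e^{2is}$ by $e^{4is}$. Brendle's theorem on tori [4] does not apply either: reflection in $C$ produces a Klein bottle, which is never embedded in $S^3$. For recent rigidity theorems in neighbouring boundary problems, cf [13] and [16].

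The method comes from [6], where the Darboux transformation of an isothermic surface is restricted to one curvature line. That line becomes a polarized curve carrying a loop of connections, its Darboux transforms are parallel sections, and passing to a transform changes the loop by a gauge transformation. A great circle on a minimal surface is a curvature line of the conjugate surface, so this point of view is available for $C$.

In the first part of the text we study the loop of connections along a great circle, in the $2\times2$ form customary for constant mean curvature surfaces. The length of the circle and the total twist of the tangent plane restrict the zeros of the trace of the holonomy. We then extend the closed Darboux transforms of the curve to the surface, and show that a surface which is extremal under two-step transformations has an additional reflection symmetry. For the relation of these transforms to Bäcklund transforms and spectral curves, cf [10] and [7]; for finite type results with boundary, cf [11].

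In the second part we adapt the two-piece property of Ros [18] to show that these transformations preserve embeddedness. Transporting embeddedness along isospectral deformations is an idea from [9], and the use of extremal surfaces together with integrable flows is familiar from [14]. The additional symmetry yields a second great circle, and comparing the two holonomies completes the proof.

## 2. Darboux transformations along a great circle

Along a great circle on a minimal surface there are two natural speeds: the speed $p$ of the curve and the speed $r$ at which the tangent plane turns about it. The quadratic differential $pr\,dx^2$ is the polarization of the curve, and we normalize the parameter so that $pr=1$.

**Def 2.1.** *Let $\omega:\mathbb R\to\mathbb R$ be smooth and $X$-periodic, and put $p=e^\omega$, $r=e^{-\omega}$. We call $L=\int_0^Xp\,dx$ the* length *and $R=\int_0^Xr\,dx$ the* twist. *The* discriminant *$\Delta$ is the trace of the holonomy, over one period, of the* loop of connections

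$$
\frac{d}{dx}+\frac12\begin{pmatrix}0&\lambda p+r\\-(\lambda^{-1}p+r)&0\end{pmatrix},\qquad\lambda\in\mathbb C^\times. \tag{2.1}
$$

Throughout we write

$$
P(v)=\begin{pmatrix}0&v\\-v^{-1}&0\end{pmatrix},\quad J=P(1),\quad\sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad\mu=\tfrac12(\lambda+\lambda^{-1}).
$$

For a matrix function $Z(\lambda)$ we put $Z^\sharp(\zeta)=\mathrm{diag}(\zeta,1)^{-1}Z(\zeta^2)\,\mathrm{diag}(\zeta,1)$. Zeros are always counted with multiplicity.

Conjugation by $J$ exchanges $\lambda$ and $\lambda^{-1}$ in (2.1). Hence $\Delta$ is an entire function of $\mu$, real for real $\mu$. The connection is unitary for $|\lambda|=1$, and for $\lambda=\pm1$ its matrix is $\frac12(r\pm p)J$. Thus

$$
|\Delta|\le2\ \text{ on }[-1,1],\qquad\Delta(\pm1)=2\cos\tfrac{R\pm L}{2}. \tag{2.2}
$$

**Lemma 2.2.** *The discriminant has order $\frac12$ and tends to $+\infty$ as $\mu\to-\infty$. If $L+R=2\pi N$ with $N\in\mathbb N$ then, outside the ray $(1,\infty)$, the function $\Delta-2$ has at most $1+2\lfloor N/2\rfloor$ zeros and $\Delta+2$ has at most $2\lceil N/2\rceil$ zeros.*

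Namely, the $\sharp$-form of the matrix in (2.1) is $\frac12(\zeta P(p)+\zeta^{-1}P(r))$. The periodic gauge transformations $\mathrm{diag}(\sqrt p,\sqrt r)$ and $1+\frac{\omega'}{2\zeta}J\sigma$, applied in turn, take it to $\frac\zeta2J+O(\zeta^{-1})$. With $k=\sqrt{\mu/2}$ we obtain

$$
\Delta=2\cos Xk+O\big(|k|^{-1}e^{X|\mathrm{Im}\,k|}\big),
$$

which gives the first two claims. Put $\mu_j=2((j+\frac12)\pi/X)^2$. For large $j$, Rouché's theorem shows that the disc $|\mu|<\mu_j$ contains exactly $1+2\lfloor j/2\rfloor$ zeros of $\Delta-2$ and exactly $2\lceil j/2\rceil$ zeros of $\Delta+2$.

For $\lambda\ge1$ the connection is real. Let $\theta(\mu)$ be its rotation number, that is, the mean angle through which a real parallel section turns per period. It is continuous in $\mu$. Moreover, $\theta\in\pi\mathbb Z$ exactly when $|\Delta|\ge2$, and then $\Delta$ has the sign $(-1)^{\theta/\pi}$. We have $\theta(1)=N\pi$, while the gauge transformations above give $\theta(\mu_j)=(j+\frac12)\pi+o(1)$.

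For an integer $m$ with $N<m\le j$, consider the first and the last point of $[1,\mu_j]$ where $\theta=m\pi$. Both lie in $(1,\mu_j)$ and are limits of points where $|\Delta|<2$, so both are zeros of $\Delta-2(-1)^m$. If they coincide, then $|\Delta|\le2$ nearby and the zero is at least double. Subtracting these two zeros for each $m$ from the totals gives the stated bounds.

Two cases will be needed.

**Cor 2.3.**

(i) *If $L+R=6\pi$ and $\Delta+2$ vanishes to second order at $\mu=\pm1$, then all zeros of $\Delta+2$ lie in $[-1,\infty)$, and $\Delta^2-4$ has exactly one zero in $(-\infty,-1)$, which is simple.*

(ii) *If $L=R=2\pi$, then all zeros of $\Delta-2$ lie in $[-1,\infty)$, and $\Delta+2$ has no zero in $(-\infty,-1)$.*

In (i) the four zeros allowed by Lemma 2.2 are located at $\pm1$. By Hadamard's factorization, the positive function $\Delta+2$ then has negative logarithmic derivative on $(-\infty,-1)$. There it decreases from $+\infty$ to $0$, which gives the claim.

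In (ii) two of the three zeros allowed for $\Delta-2$ are $\pm1$, by (2.2). A zero outside $[-1,\infty)$ would therefore be real, and all three would be simple. Since $\Delta\to+\infty$ as $\mu\to-\infty$, we would find $\Delta>2$ immediately to the right of $-1$, contrary to (2.2).

Finally, suppose that $\Delta=-2$ at $\lambda=-\kappa<0$. Then there is a real antiperiodic parallel section $(\psi_1,\psi_2)$. The polar angles $\vartheta$ of $(\psi_1,\psi_2)$ and $\tilde\vartheta$ of $(\psi_1/\kappa,\psi_2)$ change over a period by the same odd multiple of $\pi$. However,

$$
\vartheta'=\tfrac r2-\tfrac p2(\kappa^{-1}\cos^2\vartheta+\kappa\sin^2\vartheta)<\tfrac r2,\qquad
\tilde\vartheta'=-\tfrac p2+\tfrac r2(\kappa\cos^2\tilde\vartheta+\kappa^{-1}\sin^2\tilde\vartheta)>-\tfrac p2,
$$

so this change lies strictly between $-\pi$ and $\pi$, a contradiction.

We now pass from the curve to the surface. For a smooth real function $\omega$ of $z=x+iy\in\mathbb C$, again with $p=e^\omega$ and $r=e^{-\omega}$, define the 1-form $\alpha_\lambda$ by

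$$
\alpha^\sharp=\tfrac12\big(\zeta P(p)\,dz+(\omega_z\,dz-\omega_{\bar z}\,d\bar z)\,\sigma+\zeta^{-1}P(r)\,d\bar z\big). \tag{2.3}
$$

It satisfies $\alpha_{1/\bar\lambda}^*=-\alpha_\lambda$, and it restricts to (2.1) on any horizontal line where $\omega_y=0$. The connections $d+\alpha_\lambda$ are all flat if and only if

$$
\omega_{xx}+\omega_{yy}+2\sinh2\omega=0. \tag{2.4}
$$

As in [6, Lemma 2.6], a Darboux transformation acts on the loop by a gauge transformation. Here the gauge transformation has the shape of a Lax matrix of a discrete constant mean curvature net, cf [3].

**Def & Lemma 2.4.** *Let $\omega$ solve (2.4), let $0<\kappa<1$, and let $\ell$ be a line subbundle of $\mathbb C\times\mathbb C^2$, parallel for $d+\alpha_{-\kappa}$ and spanned by $\psi$. Put*

$$
w=\Big(\frac{\kappa\,|\psi|^2}{|\psi_1|^2+\kappa^2|\psi_2|^2}\Big)^{1/2},\quad
\rho=\frac{(1-\kappa^2)\,w}{\kappa\,|\psi|^2},\quad
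G(\lambda)=\begin{pmatrix}\rho\,\psi_1\bar\psi_2&\lambda w+w^{-1}\\-(\lambda^{-1}w+w^{-1})&\rho\,\bar\psi_1\psi_2\end{pmatrix}. \tag{2.5}
$$

*Then the* Darboux transform *$\hat\omega=\log w^2-\omega$ solves (2.4), and its form (2.3) is $\hat\alpha=G^{-1}\alpha\,G+G^{-1}dG$.*

To verify this, take the last formula as the definition of $\hat\alpha$. From $w^{-1}-\kappa w=\rho|\psi_1|^2$ and $\kappa^{-1}w-w^{-1}=\rho|\psi_2|^2$ we see that $G(-\kappa)$ has rank one and image $\ell$. It follows that

$$
\det G=\lambda+\lambda^{-1}+\kappa+\kappa^{-1};\qquad\text{also}\qquad G(1/\bar\lambda)^*=\mathrm{adj}\,G(\lambda).
$$

Hence $\hat\alpha$ has the same reality property as $\alpha$. At $\lambda=-\kappa$ the columns of $dG+\alpha G$ lie in $\ell=\ker\mathrm{adj}\,G$, so $\hat\alpha$ has no pole there. By reality it has no pole at $-1/\kappa$ either.

Now $G^\sharp=\zeta P(w)+(\text{diagonal})+\zeta^{-1}P(w^{-1})$. Therefore $\hat\alpha^\sharp(\partial_z)$ is a polynomial of degree one in $\zeta$. Letting $\zeta\to\infty$ and $\zeta\to0$, we find its coefficients to be

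$$
\tfrac12P(w)^{-1}P(p)P(w)=\tfrac12P(w^2r)\quad\text{and}\quad\big(\tfrac{w_z}{w}-\tfrac{\omega_z}{2}\big)\sigma=\tfrac12\hat\omega_z\,\sigma .
$$

The $d\bar z$-part follows by reality. Thus $\hat\alpha$ is the form (2.3) of $\hat\omega$, and it is flat.

Next fix $X,Y>0$ and $\gamma=\frac X2+iY$. We call a smooth solution of (2.4) *symmetric* if

$$
\omega(\bar z)=\omega(z)=\omega(z+\gamma).
$$

It is then periodic for the lattice $\Gamma=\mathbb Z\gamma+\mathbb Z\bar\gamma$, which contains $X$ and $2iY$. Let $dF_\lambda=F_\lambda\alpha_\lambda$ with $F_\lambda(0)=1$. The *monodromies* $M_\delta=F(\delta)$, $\delta\in\Gamma$, commute and satisfy $F(z+\delta)=M_\delta F(z)$. Symmetry and reality give

$$
F_\lambda(\bar z)=\overline{F_{\bar\lambda}(z)}=JF_{1/\lambda}(z)J^{-1}. \tag{2.6}
$$

From now on $L$, $R$ and $\Delta=\mathrm{tr}\,M_X$ refer to the real axis.

A *Killing field* of $\omega$ is a non-zero, $\Gamma$-periodic, trace free solution of $d\xi=[\xi,\alpha]$ that is a Laurent polynomial in $\lambda$. Thus $\xi=F^{-1}\xi(0)F$, where $\xi(0)$ commutes with all monodromies. We use the finite type theorem of [17], see also [2] and [5]:

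**Thm 2.5.** *Every smooth solution of (2.4) that is periodic for a lattice has a Killing field periodic for that lattice.*

**Lemma 2.6.** *Let $\xi$ be a Killing field of a symmetric solution $\omega$.*

(i) *There are odd integers $d\ge d'$ and constants $c,c'\ne0$ such that the highest and the lowest terms of $\xi^\sharp$ are, respectively,*

$$
c\,\zeta^d\big(P(p)+2\zeta^{-1}\omega_z\,\sigma+\dots\big)\quad\text{and}\quad c'\zeta^{d'}\big(P(r)-2\zeta\,\omega_{\bar z}\,\sigma+\dots\big).
$$

*In particular, $\det\xi$ has $d-d'$ zeros in $\mathbb C^\times$, and $\xi(0)$ determines $\omega$.*

(ii) *For $|\lambda|=1$ we have $\mathrm{tr}\,\xi\xi^*=2|\det\xi|$.*

(iii) *The symmetric solutions that have a Killing field of prescribed determinant form a $C^\infty$-compact set.*

The highest coefficient of $\xi^\sharp$ commutes with $P(p)$, so it equals $cP(p)$ for some function $c$. Odd coefficients of $\xi^\sharp$ are off-diagonal and even ones are diagonal. Hence $d$ is odd and the next coefficient has the form $a\sigma$. The $\zeta^d$-terms of $d\xi=[\xi,\alpha]$ read $dc=0$ and $a=2c\,\omega_z$. The lowest terms are treated in the same way, and $\det\xi=c^2\lambda^d+\dots+c'^2\lambda^{d'}$. Since $\omega$ and $\omega_z$ can be read off from $\xi$, the equation $d\xi=[\xi,\alpha]$ is an autonomous system for $\xi$. This proves (i).

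For all but finitely many $\lambda$ on the unit circle, $M_X\in SU(2)$ has distinct eigenvalues. As $\xi(0)$ commutes with $M_X$ and $F$ is unitary, $\xi$ is a normal matrix there, which gives (ii).

The determinant fixes $d$, $d'$ and $c^2$, and by (ii) it bounds all coefficients of $\xi$. By (i) it then bounds $p$, $r$ and $\omega_z$, and the autonomous system bounds all derivatives. This gives (iii).

Choose $\kappa_0\in(0,1)$ so that $\Delta>2$ at $\lambda=-\kappa$ for all $\kappa\in(0,\kappa_0)$. The real matrix $M_X(-\kappa)$ then has two real eigenlines $\ell^+_\kappa$ and $\ell^-_\kappa$, for its larger and its smaller eigenvalue. These describe the closed Darboux transforms of the curve $y=0$. We extend them by parallel transport and denote the resulting transforms of $\omega$ by $D^\pm_\kappa\omega$.

**Lemma 2.7.** *The transforms $D^\pm_\kappa\omega$ are symmetric solutions, with monodromies $G(0)^{-1}M_\delta\,G(0)$ and Killing field $G^{-1}\xi G$. Here $G(0)$ is the value at $z=0$, and it commutes with $J$ for $\lambda=\pm1$. With $D_0^\pm\omega=\omega$, the transforms depend $C^\infty$-continuously on $\kappa\in[0,\kappa_0)$.*

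Indeed, all monodromies preserve the eigenlines, so the bundle $\ell$ and the matrix $G$ are $\Gamma$-periodic. By (2.6) we have $\ell(\bar z)=\overline{\ell(z)}$. Hence the transform is symmetric, and $G(0)$ is a real combination of $1$ and $J$ for $\lambda=\pm1$.

The images of $G$ at $\lambda=-\kappa$ and $\lambda=-1/\kappa$ are $\ell$ and $\ell^\perp$. Both are eigenlines of the holonomy for simple eigenvalues, so $\xi$ preserves them. Consequently $G^{-1}\xi G$ has no poles in $\mathbb C^\times$.

For small $\kappa$ we may write $\psi=(\zeta v_1,v_2)$, where $\zeta^2=-\kappa$ and $v$ is an eigenvector of $\xi^\sharp(\zeta)$. By Lemma 2.6 (i) the line of $v$ converges smoothly to an eigenline of $P(r)$ as $\kappa\to0$, so $|v_1/v_2|\to r$. Therefore

$$
w^2=\frac{\kappa|v_1|^2+|v_2|^2}{|v_1|^2+\kappa|v_2|^2}\to p^2,
$$

which gives continuity at $\kappa=0$.

A second transform is computed algebraically from the data of $\omega$, as in the permutability theorem [6, Thm 2.8]. This leads to a criterion for symmetry.

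**Lemma 2.8.** *If a symmetric solution satisfies $(D^-_{\kappa'}D^+_\kappa\omega)(0)\le\omega(0)$ for all $\kappa,\kappa'\in(0,\kappa_0)$, then it is even in $x$.*

We work at $z=0$ and take $\kappa$ small. By the preceding argument, $\ell^+_\kappa$ and $\ell^-_\kappa$ are spanned by $(t,1)$ and $(s,1)$, with distinct non-zero real numbers $t=t(\kappa)$ and $s=s(\kappa)$. Let $w$, $\rho$ and $G$ belong to $\psi=(t,1)$. The eigenline used in the second step is spanned by

$$
\phi=\mathrm{adj}\,G(-\kappa')\binom{s(\kappa')}{1}
=\binom{\rho t\,s(\kappa')-w^{-1}+\kappa'w}{\rho t-(w/\kappa'-w^{-1})\,s(\kappa')}.
$$

By continuity this remains true at $\kappa'=\kappa$, where $\phi=\rho(s-t)\,(t,-1)$. With $\tau=\phi_1/\phi_2$, (2.5) gives

$$
(D^-_{\kappa'}D^+_\kappa\omega)(0)-\omega(0)=\log\frac{\kappa'(1+\tau^2)}{\tau^2+\kappa'^2}-\log\frac{\kappa(1+t^2)}{t^2+\kappa^2}. \tag{2.7}
$$

At $\kappa'=\kappa$ we have $\tau=-t$, whatever the value of $s$. Thus (2.7) vanishes there, and the derivative of $s$ does not contribute to that of $\tau$:

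$$
\frac{\partial_{\kappa'}\tau}{\tau}=\frac{w\,(\kappa^2+st)}{\rho\,\kappa^2t\,(s-t)}=\frac{(1+t^2)(\kappa^2+st)}{\kappa(1-\kappa^2)\,t\,(s-t)}.
$$

The derivative of (2.7) at $\kappa'=\kappa$ is therefore

$$
\frac{1}{\kappa(t^2+\kappa^2)}\Big(t^2-\kappa^2-\frac{2t(\kappa^2+st)}{s-t}\Big)=\frac{t+s}{\kappa\,(t-s)} .
$$

By hypothesis it vanishes, so $s=-t$. Hence a Killing field $\xi$ is off-diagonal at $z=0$ for all small negative $\lambda$, and thus for all $\lambda$.

Now $-\sigma\,\xi(-z)\,\sigma$ is a Killing field of $\omega(-z)$, and it agrees with $\xi$ at $z=0$. Lemma 2.6 (i) yields $\omega(-z)=\omega(z)$. As $\omega$ is even in $y$, it is even in $x$.

## 3. Embedded minimal Möbius bands

We identify $S^3$ with $SU(2)$, inside the space $\mathbb R^4$ of its real multiples. Let $\Pi$ be the plane spanned by $1$ and $J$, and let $C=S^3\cap\Pi$. Immersions are understood to be smooth up to the boundary.

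For a solution of (2.4) put $f=F_1F_{-1}^{-1}$ and $n=F_1\,i\sigma\,F_{-1}^{-1}$, cf [2]. Differentiation shows that $f$ is a minimal immersion with unit normal $n$ and fundamental forms

$$
\mathrm I=p^2(dx^2+dy^2),\qquad\mathrm{II}=2\,dx\,dy. \tag{3.1}
$$

With $e_1=rf_x$ and $e_2=rf_y$, the structure equations give

$$
\begin{aligned}
&f_x=pe_1,\quad(e_1)_x=-pf,\quad(e_2)_x=rn,\quad n_x=-re_2&&\text{where }\omega_y=0,\\
&f_y=pe_2,\quad(e_2)_y=-pf,\quad(e_1)_y=rn,\quad n_y=-re_1&&\text{where }\omega_x=0.
\end{aligned}\tag{3.2}
$$

Thus, for a symmetric solution, $f$ maps the real axis to $C$ with speed $p$, while $e_2$ rotates in $\Pi^\perp$ with speed $r$.

**Def & Lemma 3.1.** *A symmetric solution is* closed *if $M_\gamma(1)=M_\gamma(-1)\in\{J,-J\}$ and $L=2\pi$. In that case $f$ descends to the Möbius band*

$$
\Sigma=\{0\le y\le Y\}/(z\sim\bar z+\gamma)
$$

*and maps $\partial\Sigma$ diffeomorphically onto $C$. Moreover, $R\in4\pi\mathbb N$, and $\Delta+2$ vanishes to second order at $\mu=\pm1$. Up to congruence, every minimal immersion of a compact Möbius band that maps the boundary diffeomorphically onto a great circle arises in this way.*

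Namely, (2.6) gives $f(\bar z+\gamma)=M_\gamma(1)J\,f(z)\,(M_\gamma(-1)J)^{-1}$. As the image of $f$ spans $\mathbb R^4$, the condition on $M_\gamma$ is equivalent to $f(\bar z+\gamma)=f(z)$.

Near $\lambda=1$, and likewise near $\lambda=-1$, write $M_\gamma=\exp(\vartheta E)$. Here $\vartheta$ and $E$ are holomorphic with $E^2=-1$, and at the point itself $E=J$ and $\vartheta=\pm\frac\pi2$. By (2.6),

$$
M_{\bar\gamma}(\lambda)=\exp\big(\vartheta(\lambda^{-1})\,JE(\lambda^{-1})J^{-1}\big).
$$

This commutes with $M_\gamma(\lambda)$, which forces $JE(\lambda^{-1})J^{-1}=E(\lambda)$. Since $X=\gamma+\bar\gamma$, we obtain $\Delta=2\cos(\vartheta(\lambda)+\vartheta(\lambda^{-1}))$. The argument of the cosine is a holomorphic function of $\mu$, equal to $\pm\pi$ at the point. This gives the double zeros, and (2.2) then gives $R\in4\pi\mathbb N$.

Conversely, the orientable double cover of a minimal Möbius band is conformally a cylinder $\{0\le y\le Y\}/X\mathbb Z$. Its deck transformation is anticonformal and has no fixed points, so it is $z\mapsto\bar z+\gamma$. The holomorphic function $\mathrm{II}_{xx}-i\,\mathrm{II}_{xy}$ is imaginary on the boundary, hence constant. It is not zero, since a Möbius band cannot be immersed in a great 2-sphere. After rescaling $z$ and choosing the normal we obtain (3.1), and the Gauss equation is (2.4).

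The boundary is geodesic, so $\omega_y=0$ there, and even reflection extends $\omega$ to a symmetric solution. By Bonnet's theorem the given immersion is congruent to $f$, and so $\omega$ is closed.

We call a closed solution *embedded* if $f:\Sigma\to S^3$ is injective. The next lemma adapts the argument of [18] to great spheres through $C$. It will be important that it applies to limits as well.

**Lemma 3.2.** *Let $\omega$ be a $C^\infty$-limit of embedded closed solutions, and let $a\in\Pi^\perp$ be a unit vector. Then the set $\Sigma^+=\{\langle f,a\rangle>0\}\subset\Sigma$ is connected, and $f$ is injective on it.*

Put $h=\langle\,\cdot\,,a\rangle$ and let $U=\{h>0\}$ be the corresponding open hemisphere. On any minimal surface, $h$ is an eigenfunction of the Laplacian with eigenvalue $2$. Thus, whenever $v=(h-\varepsilon)_+$ has compact support in the interior of the surface,

$$
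\int|\nabla v|^2-2v^2=2\varepsilon\int v. \tag{3.3}
$$

If the surface is two-sided and stable, it follows that

$$
\int|\mathrm{II}|^2v^2\le2\varepsilon\cdot\mathrm{area}. \tag{3.4}
$$

The map $f:\Sigma^+\to U$ is proper, since $h=0$ on $C$. Two of its sheets through a common point are limits of disjoint minimal discs. They cannot cross, so by the maximum principle they coincide near that point. Hence $S=f(\Sigma^+)$ is a properly embedded minimal surface in $U$, and $f:\Sigma^+\to S$ is a finite covering. Each component of $S$ is two-sided and separates $U$. No component is stable, by (3.4), because the area is finite and $\mathrm{II}$ vanishes nowhere.

Suppose that a component were covered more than once. Over each of its compact subdomains, the approximating embeddings would contain two disjoint normal graphs. By Harnack's inequality their normalized differences would subconverge to a positive Jacobi field, and the component would be stable. Thus $f$ is injective on $\Sigma^+$.

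Now suppose that $S$ has two components $S_1$ and $S_2$. Let $W$ be the closed region of $U$ between them, and fix an arc in $W$ that joins them. For small regular values $\varepsilon$ of $h|_S$, the compact region $W_\varepsilon=W\cap\{h\ge\varepsilon\}$ has mean convex faces meeting at angles less than $\pi$. It is therefore a barrier for the Plateau problem, cf [15] and [18].

Minimize area in $W_\varepsilon$ among oriented surfaces that are homologous to $S_1\cap\{h\ge\varepsilon\}$ and have the same boundary. In $\{h>\varepsilon\}$ the minimizer is a smooth, embedded, two-sided, stable minimal surface. This includes any component that lies in $S_1\cup S_2$, since variations to one side suffice to test stability. The minimizer meets the fixed arc, and its area is at most that of $S_1$.

By the curvature estimates for stable surfaces [19], these minimizers subconverge smoothly on compact subsets of $U$ as $\varepsilon\to0$. The limit is non-empty, and it is totally geodesic by (3.4), applied with $2\varepsilon$. Hence $W$ contains a half great sphere $U\cap\{h'=0\}$, where $h'$ is a linear function independent of $h$.

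By the maximum principle this half sphere does not touch $S_1$, so we may assume $h'>0$ on $S_1$. As $h'$ is also an eigenfunction with eigenvalue $2$, (3.3) yields

$$
\int_{S_1}h'^2\,\Big|\nabla\frac{v}{h'}\Big|^2=\int_{S_1}|\nabla v|^2-2v^2\to0\qquad\text{as }\varepsilon\to0.
$$

Thus $h/h'$ is constant on $S_1$, and $S_1$ lies in a great sphere. This contradicts (3.1), so $\Sigma^+$ is connected.

**Cor 3.3.** *For $\omega$ as in Lemma 3.2 we have $R=4\pi$, and $n\notin\Pi^\perp$ in the interior of $\Sigma$.*

To see this write $R=2\pi m$, where $m\ge2$ by Lemma 3.1, and consider the zero set of $u=\langle f,a\rangle$. It contains $\partial\Sigma$. There $u_y=p\langle e_2,a\rangle$ has $2m$ simple zeros, and each of them is a trivalent vertex of the zero set.

The singular zeros of $u$ in the interior are the points where $n=\pm a$. At such a point the Hessian of $u$ is $\pm\mathrm{II}$, so the point is a vertex of valence four. If there are $k$ of them, the zero set has Euler characteristic

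$$
(2m+k)-(3m+2k)=-m-k.
$$

As $\chi(\Sigma)=0$, the Euler characteristics of the nodal domains add up to $m+k$. By Lemma 3.2, applied to $\pm a$, there are two nodal domains, and each has Euler characteristic at most $1$. Hence $m=2$, and $k=0$ for every $a$.

**Cor 3.4.** *Among closed solutions, embeddedness is an open and closed condition. If $\omega$ is closed and embedded, then so are all $D^\pm_\kappa\omega$.*

Openness is clear, as $\Sigma$ is compact. A limit $f$ of embeddings is injective on $\partial\Sigma$, and by Lemma 3.2 it is injective off $f^{-1}(C)$. It remains to exclude an interior point that is mapped to $C$. If $C$ were tangent to the surface there, we would have $n\in\Pi^\perp$, contrary to Cor 3.3. If $C$ were transverse, the interiors of the approximating bands would meet their own boundary. Thus the limit is embedded.

By Lemma 2.7 the transforms $D^\pm_\kappa\omega$ have the same $M_\gamma(\pm1)$ as $\omega$. Their length lies in $2\pi\mathbb N$ and is continuous in $\kappa$, so they are closed. They form two continuous paths starting at $\omega$, hence they are embedded.

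Embeddedness also fixes the length and the twist of any geodesic asymptotic line across the band.

**Lemma 3.5.** *If $\omega$ is closed and embedded, and $\omega_x=0$ on a vertical line, then along that line*

$$
\int_0^Yp\,dy=\int_0^Yr\,dy=\pi .
$$

By (3.2) the line is mapped to a great circle that leaves $C$ orthogonally. This circle meets $C$ exactly when $\int p\,dy\in\pi\mathbb Z$, and by embeddedness that first happens again at $y=Y$.

Similarly, $n$ rotates with speed $r$ in the plane spanned by the initial vectors $n\in\Pi^\perp$ and $e_1\in\Pi$. So $n\in\Pi^\perp$ exactly when $\int r\,dy\in\pi\mathbb Z$. By Cor 3.3 this, too, first happens again at $y=Y$.

A given band is not known to contain such a line. The Darboux transformation supplies one on a band with the same invariants.

**Lemma 3.6.** *For every embedded closed solution $\omega$ there is an embedded closed solution $\omega^*$ that is even in $x$ and has the same $\gamma$ and the same traces $\mathrm{tr}\,M_\delta(\lambda)$.*

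Fix a Killing field $\xi$ of $\omega$. Consider all embedded closed solutions that have the same $\gamma$, the same traces, and a Killing field with determinant $\det\xi$. This set is compact, by Lemma 2.6 (iii) and Cor 3.4. It is invariant under all $D^\pm_\kappa$, by Lemma 2.7 and Cor 3.4; note that $\kappa_0$ depends only on $\Delta$. A member whose value at $z=0$ is maximal satisfies the hypothesis of Lemma 2.8, and we take it as $\omega^*$.

We now have two great circles at our disposal, and can compare their discriminants.

**Thm 3.7.** *A compact embedded minimal Möbius band in $S^3$ whose boundary is a great circle is congruent to the Lawson band (1.1).*

By Lemma 3.1 the band comes from an embedded closed solution $\omega$. It has $L=2\pi$ and $R=4\pi$, so $\Delta$ satisfies the hypotheses of Cor 2.3 (i).

For the solution $\omega^*$ of Lemma 3.6, along the line $x=0$,

$$
\alpha_\lambda(\partial_y)=\frac i2\begin{pmatrix}0&\lambda p-r\\\lambda^{-1}p-r&0\end{pmatrix}.
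$$

A constant diagonal matrix conjugates this to the matrix of (2.1), with $-\lambda$ in place of $\lambda$. Over the period $2Y$ both length and twist equal $2\pi$, by Lemma 3.5. As $\omega$ and $\omega^*$ have the same traces, the monodromy of $\omega$ itself satisfies

$$
\mathrm{tr}\,M_{2iY}=\tilde\Delta(-\mu),
$$

where $\tilde\Delta$ is a discriminant as in Cor 2.3 (ii).

Let $\xi$ be a Killing field of $\omega$. After dividing by scalar linear factors, we may assume that it vanishes at no $\lambda\in\mathbb C^\times$. Every monodromy commutes with $\xi(0)$, so there are holomorphic functions $g_\delta$ on $\mathbb C^\times$ with

$$
M_\delta=\tfrac12\mathrm{tr}\,M_\delta+g_\delta\,\xi(0),\qquad(\mathrm{tr}\,M_\delta)^2-4=-4g_\delta^2\det\xi. \tag{3.5}
$$

Consider a zero $\lambda$ of $\det\xi$. By Lemma 2.6 (ii) it is not on the unit circle, so $\mu\notin[-1,1]$. By (3.5), each of $M_\gamma$ and $M_{\bar\gamma}$ has a double eigenvalue $\pm1$ there. Since $X=\gamma+\bar\gamma$ and $2iY=\gamma-\bar\gamma$, we conclude that

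$$
\Delta(\mu)=\tilde\Delta(-\mu)\in\{2,-2\}.
$$

Suppose that the common value is $-2$. Then $\mu>1$ by Cor 2.3 (i), so $\tilde\Delta+2$ has a zero in $(-\infty,-1)$, contrary to Cor 2.3 (ii). Hence the common value is $2$, and Cor 2.3 (ii) gives $\mu<-1$. Thus $\mu$ is the unique zero of $\Delta^2-4$ in $(-\infty,-1)$, and this zero is simple. By (3.5), $\det\xi$ has at most two zeros in $\mathbb C^\times$.

In Lemma 2.6 (i) we therefore have $d-d'\in\{0,2\}$. In the first case $\omega_z=0$. In the second case the two expressions for the middle coefficient give $c\,\omega_z+c'\omega_{\bar z}=0$. Either way $\omega$ is constant in some real direction, and then also in the reflected direction. Hence $\omega_x\equiv0$ or $\omega_y\equiv0$.

If $\omega_y\equiv0$, choose a critical point $x_0$ of the periodic function $\omega(x)$. Lemma 3.5 gives $\omega(x_0)=0$, and then (2.4) gives $\omega\equiv0$. This is impossible, since $L\ne R$.

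Thus $\omega_x\equiv0$. By (3.2) and Lemma 3.5, every vertical segment of $\Sigma$ is mapped to a half great circle that leaves $C$ in the direction $e_2\in\Pi^\perp$. Along $C$ the speeds $p$ and $r$ are constant, with $r/p=R/L=2$. So $e_2$ turns at rate $2$ with respect to arc length $s$ on $C$. Identifying each of $\Pi$ and $\Pi^\perp$ suitably with $\mathbb C$, we obtain (1.1).

In terms of boundary singularities, Thm 3.7 says that there is, up to congruence, exactly one minimal hypercone in $\mathbb R^4$ that is bounded by a 2-plane and whose link is a smoothly embedded Möbius band.

## References

1. J Bernstein, D Ketover: preprint on minimal surfaces in $S^3$ spanning a great circle (cited from memory)
2. A Bobenko: *All constant mean curvature tori in $\mathbb R^3$, $S^3$, $H^3$ in terms of theta-functions*; Math Ann 290, 209–245 (1991)
3. A Bobenko, U Pinkall: *Discretization of surfaces and integrable systems*; Oxford Lect Ser Math Appl 16, 3–58 (1999)
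4. S Brendle: *Embedded minimal tori in $S^3$ and the Lawson conjecture*; Acta Math 211, 177–190 (2013)
5. F Burstall, D Ferus, F Pedit, U Pinkall: *Harmonic tori in symmetric spaces and commuting Hamiltonian systems on loop algebras*; Ann Math 138, 173–212 (1993)
6. F Burstall, U Hertrich-Jeromin, C Müller, W Rossman: *Semi-discrete isothermic surfaces*; Geom Dedicata 183, 43–58 (2016)
7. E Carberry, K Leschke, F Pedit: *Darboux transforms and spectral curves of constant mean curvature surfaces revisited*; Ann Global Anal Geom 43, 299–329 (2013)
8. R Hardt, L Simon: *Boundary regularity and embedded solutions for the oriented Plateau problem*; Ann Math 110, 439–486 (1979)
9. L Hauswirth, M Kilian, M Schmidt: *Properly embedded minimal annuli in $\mathbb S^2\times\mathbb R$*; EPrint arXiv:1210.5953 (2012)
10. U Hertrich-Jeromin, F Pedit: *Remarks on the Darboux transform of isothermic surfaces*; Doc Math 2, 313–333 (1997)
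11. M Kilian, G Smith: *On the elliptic sinh-Gordon equation with integrable boundary conditions*; Nonlinearity 34 (2021)
12. H B Lawson: *Complete minimal surfaces in $S^3$*; Ann Math 92, 335–374 (1970)
13. R López: *Constant mean curvature disks with circular boundary in the 3-sphere and in hyperbolic space*; EPrint arXiv:2609.39790 (2026)
14. W Meeks, J Pérez, A Ros: *Properly embedded minimal planar domains*; Ann Math 181, 473–546 (2015)
15. W Meeks, S-T Yau: *The existence of embedded minimal surfaces and the problem of uniqueness*; Math Z 179, 151–168 (1982)
16. D Parise, J Zhu: *Uniqueness of free boundary minimal annuli*; EPrint arXiv:2609.17512 (2026)
17. U Pinkall, I Sterling: *On the classification of constant mean curvature tori*; Ann Math 130, 407–451 (1989)
18. A Ros: *A two-piece property for compact minimal surfaces in a three-sphere*; Indiana Univ Math J 44, 841–849 (1995)
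19. R Schoen: *Estimates for stable minimal surfaces in three dimensional manifolds*; Ann Math Stud 103, 111–126 (1983)
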